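\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}

\def\eps{\varepsilon}
\def\E{{\mathbb E}}
\def\prob{{\mathbb P}}
\def\ind{{\mathbb I}}
\def\reals{{\mathbb R}}
\def\bbV{{\mathbb V}}
\def\bbD{{\mathbb D}}
\def\bbG{{\mathbb G}}
\def\cK{{\cal K}}
\def\cA{{\cal A}}
\def\cE{{\cal E}}
\def\cF{{\cal F}}
\def\cT{{\cal T}}
\def\cD{{\cal D}}
\def\one{{\sf 1}}
\def\sT{{\sf T}}
\def\se{{\sf e}}
\def\val{{\sf Val}}
\def\Tr{{\sf Tr}}
\def\normal{{\sf N}}
\def\ii{{\rm i}}
\def\de{{\rm d}}
\def\im{\operatorname{Im}}
\def\re{\operatorname{Re}}
\def\bm{\bar m}
\def\tx{\widetilde x}

\title{Hyperbolic Programming Lower Bounds for\\ Hidden Clique and Hidden Submatrix Problems}
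\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A symmetric $n\times n$ matrix has independent random entries, and we wish to decide whether some $k\times k$ principal submatrix has an elevated mean. The hidden clique problem is the best known example. The Sum of Squares (SOS) hierarchy is known to fail at constant degree when $k\le n^{1/2-\eps}$, but this leaves room for a better convex relaxation.

We show that the same barrier holds for every relaxation that is described by a hyperbolic polynomial of degree $n^{O(1)}$ and receives the data through its objective. This class contains all polynomial-size linear and semidefinite extended formulations, and is strictly larger. For $k\le n^{1/2-\eps}$, no such relaxation can certify that the $k$-vertex subgraphs of a uniformly random graph have density bounded away from $1$. For the Gaussian hidden submatrix problem with bounded mean shift $\mu$, the associated test fails whenever $\mu k^2\le n^{1-\eps}$. The exponents are optimal.

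The proof shows that the pseudo-calibrated witness lies, up to a small error, in every hyperbolicity cone of polynomial degree. It uses an inequality for holomorphic functions on a polydisc in place of random matrix estimates.
\end{abstract}

\tableofcontents

\section{Introduction}

Many high-dimensional testing problems can be solved by exhaustive search at signal strengths far below those required by any known efficient method. Convex relaxation is the most systematic source of efficient methods. It is therefore natural to ask whether such a gap reflects the few relaxations that have been analyzed, or persists for all tractable ones. We study this question for the hidden clique and hidden submatrix problems.

The data form a symmetric matrix $A\in\reals^{n\times n}$ with zero diagonal. Two laws $P_0,P_1$ on $\reals$ are given, and the task is to choose between the following.
\begin{description}
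\item[Hypothesis $H_0$:] The variables $(A_{ij})_{i<j}$ are independent with law $P_0$.
\item[Hypothesis $H_1$:] A set $Q\subseteq[n]$ of size $k$ is drawn uniformly. Given $Q$, the variables $(A_{ij})_{i<j}$ are independent, with law $P_1$ if $i,j\in Q$ and law $P_0$ otherwise.
\end{description}
In the hidden clique problem \cite{Jer92}, $P_0$ is uniform on $\{+1,-1\}$ and $P_1=\delta_{+1}$. In the Gaussian hidden submatrix problem, $P_0=\normal(0,1)$ and $P_1=\normal(\mu,1)$. Exhaustive search detects a clique of size $(2+\eps)\log_2n$, while the known polynomial-time algorithms need $k$ of order $\sqrt n$ \cite{AKS98}. Since hidden clique is itself the starting point of many average-case reductions \cite{BR13,MW15,BBH18}, unconditional evidence for its hardness is of particular value.

Most of the evidence about convex relaxations concerns specific hierarchies. Feige and Krauthgamer \cite{FK03} treated the Lov\'asz--Schrijver hierarchy. For SOS, the first bounds are due to Meka, Potechin and Wigderson \cite{MPW15} and to Deshpande and Montanari \cite{DM15}, who reached $k\approx n^{1/3}$ at degree $4$ for both problems. Barak et al.\ \cite{BHK19} introduced pseudo-calibration and reached $k=n^{1/2-o(1)}$ at all degrees $o(\log n)$. Their method was extended to other planted models in \cite{HKP17,PR20}, and the order $\sqrt n$ has now been obtained at degree $4$ \cite{XFQT26}.

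A second line of work considers all relaxations of a given size. For linear programs, average-case bounds are known for stable sets \cite{BFP13} and random constraint satisfaction \cite{BCR19}. For semidefinite programs, Lee, Raghavendra and Steurer \cite{LRS15} proved superpolynomial bounds for constraint satisfaction, and Kothari and Lin \cite{KL26} recently obtained exponential ones. We know of no published bound for hidden clique that covers arbitrary semidefinite programs.

Semidefinite programming is, moreover, not the limit of interior point methods. These apply to the cone of any \emph{hyperbolic} polynomial, and the degree of the polynomial plays the role of the matrix size \cite{Gar59,Gul97,Ren06}. Hyperbolicity cones of polynomial degree can require exponentially large spectrahedral descriptions \cite{RRSW19}, and some have no semidefinite lift at all \cite{Ope26}. Lower bounds for semidefinite programs thus do not carry over to them. Saunderson \cite{Sau20} gave obstructions to hyperbolic lifts based on chains of faces, but these do not address random instances.

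In this paper we prove that every hyperbolic relaxation of degree $n^{O(1)}$ fails when
\begin{align}
k\le n^{1/2-\eps}.\label{eq:barrier}
\end{align}
We make no assumption on symmetry, on the number of auxiliary variables, on the size of the coefficients, or on the cost of evaluating the polynomial. More precisely:
\begin{itemize}
\item On a uniformly random graph, the relaxed density of the densest $k$-vertex subgraph is $1-o(1)$. It is asymptotically the same as if a clique had been planted.
\item For the Gaussian problem with $\mu=O(1)$, the test of \cite{DM15} fails for $\mu k^2\le n^{1-\eps}$, whichever hyperbolic relaxation is used in it. Summing all entries succeeds once $\mu k^2\gg n$.
\item The relaxed clique number of a uniformly random graph is at least a power of $n$.
\end{itemize}

The result has two limitations. First, in the range \eqref{eq:barrier} our witness puts a fraction $O(n^{-\kappa})$ of its weight on non-edges, for a small $\kappa>0$. It defeats every test with a constant relative margin, but it does not exclude a refutation of exact cliques by a smaller margin. In this respect it does not subsume \cite{BHK19}. Second, we exclude each fixed polynomial degree, and do not obtain the bound $n^{\Omega(\log n)}$ that one expects. As usual for extended formulations, the feasible set may not depend on the data. Some such restriction is needed, since linear programs can otherwise simulate general circuits \cite{ADO19}.

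Section \ref{sec:Main} states the main theorem and derives the lower bounds. Section \ref{sec:Strategy} defines the witness and explains the argument. Section \ref{sec:Proof} contains the proofs.

\section{Main results}\label{sec:Main}

\subsection{A witness for every hyperbolic relaxation}

Let $h$ be a homogeneous polynomial of degree $R\ge1$ on a finite-dimensional real vector space $\bbV$. It is \emph{hyperbolic} in direction $\se$ if $h(\se)>0$ and, for each $x\in\bbV$, all roots of $\zeta\mapsto h(x-\zeta\se)$ are real. These roots $\lambda_1(x),\dots,\lambda_R(x)$ are the \emph{eigenvalues} of $x$. The \emph{hyperbolicity cone} $\Lambda$ consists of the points whose eigenvalues are all nonnegative.

\begin{definition}
A \emph{hyperbolic relaxation of degree $R$ for sets of size $k$} is a set $\cK=\pi(\Lambda\cap\cA)$ that contains $\one_Q\one_Q^\sT$ for every $Q\subseteq[n]$ with $|Q|\le k$. Here $\Lambda$ is the cone of a hyperbolic polynomial of degree $R$, $\cA\subseteq\bbV$ is an affine subspace, and $\pi$ is an affine map into the symmetric $n\times n$ matrices. Its value on $A$ is
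\[
\val(A;\cK)=\sup\Big\{\sum_{i<j}A_{ij}X_{ij}:\ X\in\cK\Big\}.
\]
\end{definition}

A linear program with $R$ inequalities has degree $R$, and so does a semidefinite program over $R\times R$ matrices (take $h=\det$). A second-order cone has degree $2$ in any dimension. Degrees add when cones are multiplied or intersected. In particular, the degree-$d$ SOS relaxation of $\{\one_Q\one_Q^\sT:|Q|\le k\}$ is hyperbolic of degree $n^{O(d)}$.

Fix disjoint \emph{blocks} $V_1,\dots,V_k\subseteq[n]$ of size $m=\lfloor n/k\rfloor$. A \emph{cross pair} consists of two vertices in different blocks. Given an Erd\H{o}s--R\'enyi graph $G\sim\bbG(n,p)$ and $\gamma\in(0,1)$, define the weights
\begin{align}
L_{uu'}=\gamma+\frac{1-\gamma}{p}\,\ind\big(uu'\text{ is an edge of }G\big).\label{eq:L}
\end{align}
They have mean one, and they lie in $[\gamma,1/\gamma]$ if $p\ge\gamma$.

\begin{theorem}\label{thm:main}
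For every $\eps\in(0,1/2)$ and $C\ge1$ there is $\kappa_0\in(0,\eps/4]$ such that the following holds for each $\kappa\in(0,\kappa_0]$ and all large $n$. Let $2\le k\le n^{1/2-\eps}$, $\gamma=n^{-\kappa}$ and $p\in[\gamma,1/2]$. Let $\cK$ be a hyperbolic relaxation of degree at most $n^C$ for sets of size $k$.

Then, with probability at least $1-1/n$ over $G\sim\bbG(n,p)$, there is $X\in\cK$ with $\Tr X=k$ and $\sum_{u<u'}X_{uu'}=\binom k2$, such that
\begin{align}
\big|m^2X_{uu'}-L_{uu'}\big|\le n^{-\eps/2}\quad\text{for every cross pair }uu',\label{eq:marginals}
\end{align}
and all other off-diagonal entries of $X$ vanish.
\end{theorem}

Since $\gamma\ge n^{-\eps/2}$, the off-diagonal entries of $X$ are nonnegative. The proof is in Section \ref{sec:Proof}. In the rest of this section, $\kappa$ denotes $\kappa_0(\eps,C)$ and $n$ is large.

\subsection{A lower bound for Hidden Clique}

If $\cK$ is the convex hull of the matrices $\one_Q\one_Q^\sT$, $|Q|\le k$, then $\val(A;\cK)=\binom k2$ under $H_1$. Under $H_0$, a union bound gives $\val(A;\cK)=O(k^{3/2}\sqrt{\log n})$ with high probability. For a constant $c_*\in(0,1)$, the test
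\begin{align}
T(A)=\ind\Big(\val(A;\cK)\ge c_*\tbinom k2\Big)\label{eq:cliquetest}
\end{align}
therefore succeeds with this $\cK$ as soon as $k\gg\log n$. With the relaxation $\{X\succeq0,\ \Tr X\le k\}$, of degree $n+1$, it succeeds for $k\gg\sqrt n$. The next theorem shows that the exponent $1/2$ cannot be lowered.

\begin{theorem}\label{thm:clique}
Let $2\le k\le n^{1/2-\eps}$, and let $\cK$ be a hyperbolic relaxation of degree at most $n^C$ for sets of size $k$. In the hidden clique problem, under $H_0$, with probability at least $1-1/n$,
\[
\val(A;\cK)\ge(1-4n^{-\kappa})\binom k2 .
\]
Hence the test \eqref{eq:cliquetest} returns $1$ with high probability under both $H_0$ and $H_1$.
\end{theorem}

\begin{proof}
Apply Theorem \ref{thm:main} with $p=1/2$ to the graph whose edges are the pairs with $A_{uu'}=+1$. There are $m^2\binom k2$ cross pairs, so \eqref{eq:marginals} gives
\begin{align}
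\sum_{u<u':\,A_{uu'}=-1}X_{uu'}\le(\gamma+n^{-\eps/2})\binom k2\le2\gamma\binom k2 .\label{eq:nonedges}
\end{align}
The objective equals $\binom k2$ minus twice the left side. Under $H_1$ the hidden clique has value $\binom k2$.
\end{proof}

The clique number equals the maximum of $\Tr X-\sum_{u<u':\,A_{uu'}=-1}X_{uu'}$ over all matrices $X=\one_Q\one_Q^\sT$. This is the usual encoding of clique for extended formulations \cite{BFPS15}.

\begin{corollary}
For every $C$ there is $\kappa>0$ with the following property. Let $\cK$ be a hyperbolic relaxation of degree at most $n^C$ for sets of size $n$. Then the resulting upper bound on the clique number of $\bbG(n,1/2)$ is at least $n^\kappa/3$, with probability at least $1-1/n$.
\end{corollary}

\begin{proof}
Take $\eps=1/4$ and $k=\lfloor n^\kappa\rfloor$. The first bound in \eqref{eq:nonedges} is at most $(1+o(1))k/2$, while $\Tr X=k$.
\end{proof}

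\subsection{A lower bound for Hidden Submatrix}

Now let $P_0=\normal(0,1)$ and $P_1=\normal(\mu,1)$ with $\mu>0$. Following \cite{DM15}, fix a constant $c_*>0$ and consider
\begin{align}
T(A)=\ind\big(\val(A;\cK)\ge c_*\mu k^2\big).\label{eq:subtest}
\end{align}
For the exact convex hull and $c_*=1/4$, this test succeeds when $k\gg\max(1,\mu^{-2})\log n$.

\begin{theorem}\label{thm:sub}
Let $2\le k\le n$ and $k_0=\min(k,\lfloor n^{1/2-\eps}\rfloor)$. Let $\cK$ be a hyperbolic relaxation of degree at most $n^C$ for sets of size $k$. Under either hypothesis, with probability at least $1-2/n$,
\[
\val(A;\cK)\ge\sqrt{\kappa\log n}\,\binom{k_0}2 .
\]
Hence, if $\mu=O(1)$ and $\mu k^2\le n^{1-2\eps}$, the test \eqref{eq:subtest} returns $1$ with high probability under both $H_0$ and $H_1$.
\end{theorem}

\begin{proof}
Assume $H_0$. Choose $\theta$ with $\prob(A_{12}>\theta)=\gamma=n^{-\kappa}$, so that $\theta=(1+o(1))\sqrt{2\kappa\log n}$. Apply Theorem \ref{thm:main}, with $k_0$ in place of $k$ and $p=\gamma$, to the graph of entries exceeding $\theta$.

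The variables $A_{uu'}L_{uu'}$ are independent, with mean at least $(1-\gamma)\theta$ and variance at most $\gamma^{-2}$. There are at least $n^2/16$ cross pairs. By Chebyshev's inequality, the average of $A_{uu'}L_{uu'}$ over them is at least $(1-\gamma)\theta-1$ with probability $1-o(1/n)$. With the same probability, $\max|A_{uu'}|\le n^{\eps/2}$. By \eqref{eq:marginals}, the objective at $X$ is then at least $((1-\gamma)\theta-2)\binom{k_0}2$, which proves the bound.

A sample from $H_1$ is obtained from a sample from $H_0$ by increasing some entries. The off-diagonal entries of $X$ are nonnegative, so the bound persists. Finally, the assumptions on $\mu$ give $\mu k^2=O(k_0^2)$.
\end{proof}

\section{Further definitions and proof strategy}\label{sec:Strategy}

A \emph{transversal} $v=(v_1,\dots,v_k)$ has one vertex in each block, and we identify it with its set of vertices. A \emph{partial transversal} has at most one vertex in each block. The symbol $\E_v$ denotes the uniform average over transversals.

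For a set $H$ of edges on $[k]$, let $V(H)$ be the set of their endpoints. Define
\[
\chi_H(v)=\prod_{ij\in H}(L_{v_iv_j}-1),\qquad
\ell_D(v)=\sum_{H:\,|V(H)|\le D}\chi_H(v).
\]
The sum over all $H$ equals $\prod_{i<j}L_{v_iv_j}$. This is the likelihood ratio of the model in which each pair in $v$ is forced to be an edge with probability $1-\gamma$. Thus $\ell_D$ is its truncation to $D$ vertices.

Let $b(v)\in\Lambda\cap\cA$ be a point with $\pi(b(v))=\one_v\one_v^\sT$. Our witness is a small perturbation of
\begin{align}
x_b^D=\E_v\big[\ell_D(v)\,b(v)\big].\label{eq:witness}
\end{align}
This is the pseudo-calibration of \cite{BHK19}, applied to an arbitrary lift. The affine constraints and the marginals \eqref{eq:marginals} are easy to verify. The difficulty is that $\ell_D$ takes negative values, so that $x^D_b$ need not be close to $\Lambda$. In the SOS case this is resolved by factorizing the moment matrix. Here there is no matrix, and nothing is known about $b$.

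We argue by duality, as in \cite{LRS15,HKP17}. We construct a linear functional $\Psi(x,\cdot\,)$, nonnegative on $\Lambda$, which detects the negative eigenvalues of $x$. If a transversal $q$ is planted in $G$, then $\Psi(x^D_b,b(q))\ge0$. Suppose that $\Psi(x_b^D,\cdot\,)$ were a low-degree function of $G$. The planted expectation of this quantity could then be computed with the truncated likelihood ratio, and would equal the null expectation of $\Psi(x_b^D,x_b^D)$. That expectation would be nonnegative, which rules out negative eigenvalues.

The functional has to resolve eigenvalues that are polynomially small, and it is not a low-degree polynomial in any evident sense. We show that it nevertheless responds to planting like one. To this end we hide each vertex of $q$ among $\Theta$ random decoys, and give each decoy a complex variable that interpolates between unplanted and planted. Hyperbolicity makes the functional bounded and holomorphic in these variables, provided a \emph{weaker} form of positivity is already known for witnesses with some vertices pinned. Lemma \ref{lem:polydisc} then shows that terms involving many planted vertices are negligible. The use of a zero-free region to justify a truncated expansion is in the spirit of Barvinok's method \cite{Bar16}.

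This yields an induction in which each round improves the bound on the negative eigenvalues by a fixed power of $n$. Pinning a vertex gains a factor $1/m$, and there are $k\Theta$ decoys that could be pinned. The induction closes when $k\Theta/m$ is polynomially small, which is the origin of the threshold $\sqrt n$. The parameter $\gamma$ keeps the unplanted and planted weights close enough for the interpolation to exist.

\section{Proofs}\label{sec:Proof}

\subsection{Definitions and notations}

Fix $\eps$ and $C$, and set $\delta=\eps/10$. Throughout this section $R\le n^C$, $2\le k\le n^{1/2-\eps}$ and $\gamma\le p\le1/2$, where $\gamma=\gamma_n$ is a given sequence with
\[
\gamma=n^{-o(1)} .
\]
We return to $\gamma=n^{-\kappa}$ at the end of Section \ref{sec:technical}. Note that $k/m\le2n^{-20\delta}$, and that $|\ell_D(v)|\le n^D$ for fixed $D$ and large $n$.

An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $O(n^{-N})$ for every fixed $N$. Implied constants may depend on the fixed parameters and on the sequence $\gamma_n$. They never depend on $k$, $p$, $h$, $\se$, the partial transversals or the coefficient vectors involved. The open unit disc is denoted by $\bbD$.

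We use the following theorem of G{\aa}rding \cite{Gar59}; see also \cite{Ren06}. \emph{The cone $\Lambda$ is closed and convex, and $h$ is hyperbolic in every direction in the interior of $\Lambda$, with the same cone.} It follows that
\begin{align}
h(x+\ii y)\ne0\qquad\text{for all }x\in\bbV,\ y\in\operatorname{int}\Lambda.\label{eq:tube}
\end{align}
Write $x\preceq y$ if $y-x\in\Lambda$. For eigenvalues in direction $\se$, put
\[
\nu(x)=\min\{t\ge0:\ x\succeq-t\se\},\qquad
\|x\|=\max_i|\lambda_i(x)|,\qquad
|x|^2=\sum_i\lambda_i(x)^2 .
\]
The function $\nu$ is sublinear. Also $\|x\|=\max(\nu(x),\nu(-x))$, so $\|\cdot\|$ is a seminorm. By Newton's identities, $|x|^2$ is a quadratic form. We have $\|x\|\le|x|\le\sqrt R\,\|x\|$. After factoring out its kernel, $|\cdot|$ is a Euclidean norm.

\subsection{Main technical result and proof of Theorem \ref{thm:main}}\label{sec:technical}

Set
\[
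\bm=m\,n^{-\delta},\qquad\eta_t=\sqrt R\;n^{\delta(1-t)} .
\]

\begin{proposition}\label{prop:main}
Fix integers $t,r\ge0$ and $D\ge2t$. Let $\sigma$ be a partial transversal with $r$ vertices. Let $b$ be a deterministic function on transversals such that $0\preceq b(v)\preceq\se$ for all $v$, and $b(v)=0$ unless $v\supseteq\sigma$. Then, w.o.p.,
\[
\nu(x_b^D)\le\eta_t\,\bm^{-r}.
\]
\end{proposition}

We also need a bound on terms that involve many unpinned vertices.

\begin{lemma}\label{lem:lowdeg}
Fix $D,r,j\ge0$. Let $\sigma$ be a partial transversal meeting the blocks indexed by $S\subseteq[k]$, where $|S|=r$. Let $c_H(v)\in\bbV$ be deterministic vectors with $\|c_H(v)\|\le1$, which vanish unless $v\supseteq\sigma$, $|V(H)|\le D$ and $|V(H)\setminus S|\ge j$. Then, w.o.p.,
\[
\Big\|\E_v\sum_Hc_H(v)\chi_H(v)\Big\|\le\sqrt R\;m^{-r}\,n^{\delta-10\delta j}.
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:main}]
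We first prove the conclusion for a sequence $\gamma=n^{-o(1)}$. For each transversal choose $b(v)\in\Lambda\cap\cA$ with $\pi(b(v))=\one_v\one_v^\sT$. Let $\mathcal B$ be the convex hull of these points.

We choose the direction $\se$ by maximizing $h$, in analogy with the rescaling of semidefinite factorizations in \cite{BDP15}. Take $\se_0\in\operatorname{int}\Lambda$ and $\iota>0$, and let $y=x^*+\iota\se_0$, with $x^*\in\mathcal B$, maximize $h$ on $\mathcal B+\iota\se_0$. First-order optimality and Euler's identity give
\[
\partial_{b(v)+\iota\se_0}\log h(y)\le\partial_y\log h(y)=R .
\]
The left side is the sum of the eigenvalues of $b(v)+\iota\se_0$ in direction $y$, and these are nonnegative. Hence $0\preceq b(v)\preceq\se$ for $\se=Ry$.

Apply Proposition \ref{prop:main} with $r=0$, with a fixed $t\ge1+(3+2C)/\delta$, and with $D=2t$. It shows that $x_b^D+n^{-3}(x^*+\iota\se_0)\in\Lambda$ w.o.p., uniformly in $\iota$. There are finitely many graphs on $[n]$. So along some sequence $\iota\to0$, the set of graphs for which this holds is constant and $x^*$ converges. Since $\Lambda$ is closed, there is $x^*\in\mathcal B$ such that $x_b^D+n^{-3}x^*\in\Lambda$ w.o.p.

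Next apply Lemma \ref{lem:lowdeg} with $\bbV=\reals$, $R=1$ and $j=1$, first for $\sigma=\emptyset$ and then for each cross pair $\sigma=\{u,u'\}$. W.o.p.,
\[
Z:=\E_v\ell_D(v)=1+O(n^{-9\delta}),\qquad
m^2\,\E_v\big[\ell_D(v)\ind(u,u'\in v)\big]=L_{uu'}+O(n^{-9\delta}).
\]
The point $(x_b^D+n^{-3}x^*)/(Z+n^{-3})$ lies in $\Lambda$. It is an affine combination of the $b(v)$, so it also lies in $\cA$. Its image $X\in\cK$ is the same affine combination of the matrices $\one_v\one_v^\sT$. This gives the trace, the sum and the vanishing entries. Moreover $m^2X_{uu'}=L_{uu'}+O(\gamma^{-1}n^{-9\delta})$ for cross pairs, which implies \eqref{eq:marginals}.

Finally, suppose that no $\kappa_0$ has the stated property. Then there are counterexamples with parameters $(\kappa_j,n_j)$ such that $\kappa_j\to0$ and $n_j\to\infty$. Along this sequence $\gamma=n^{-o(1)}$, contradicting what we have proved.
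\end{proof}

Lemma \ref{lem:lowdeg} is proved next. Sections \ref{sec:test} to \ref{sec:interp} develop three deterministic tools, and Section \ref{sec:induction} combines them to prove Proposition \ref{prop:main}.

\subsection{Proof of Lemma \ref{lem:lowdeg}}

Call the vector in question $P$. Expand it in the products $\prod_{uu'\in E}(L_{uu'}-1)$, where $E$ ranges over sets of cross pairs. These products are orthogonal. Each one that occurs comes from a unique $H$ and a unique choice of $(v_i)_{i\in V(H)}$, and has second moment at most $\gamma^{-D^2}$.

There are $O(k^lm^l)$ such terms with $|V(H)\setminus S|=l$. Each has a coefficient of seminorm at most $m^{-r-l}$. Therefore
\[
\E|P|^2\le n^{o(1)}R\,m^{-2r}\sum_{l\ge j}(k/m)^l\le n^{o(1)}R\,m^{-2r}n^{-20\delta j}.
\]
Hypercontractivity \cite[Theorem 10.21]{OD14} states that a real polynomial $f$ of degree at most $\Delta$ in independent bits, whose values all have probability at least $\gamma$, satisfies $\|f\|_{L^\beta}\le(\beta/\gamma)^{\Delta/2}\|f\|_{L^2}$ for $\beta>2$. Apply this with $\Delta=D^2$ to each coordinate of $P$ in an orthonormal basis, and use the triangle inequality in $L^{\beta/2}$. We obtain $(\E|P|^\beta)^{1/\beta}\le n^{o(1)}(\E|P|^2)^{1/2}$ for every fixed $\beta$. Markov's inequality finishes the proof.\qed

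\subsection{A functional that detects negative eigenvalues}\label{sec:test}

\begin{lemma}\label{lem:test}
Let $0<\phi\le1/10$, $\varrho>0$ and $\eta_*\ge4\varrho$. There is a function $\Psi:\bbV\times\bbV\to\reals$, linear in its second argument, with the following properties.
\begin{itemize}
\item[$(a)$] $\Psi(x,y)\ge0$ for $y\in\Lambda$, and $|\Psi(x,y)|\le R\|y\|$ for all $y$.
\item[$(b)$] $\Psi(x,x)\le4R\varrho\,e^{-\eta_*/(4\varrho)}-\frac12\eta_*\,\ind(\nu(x)\ge\eta_*)$.
\item[$(c)$] Let $\cT=\{x\in\bbV+\ii\bbV:\ \im(e^{\ii\phi}x)+2\varrho\se\in\operatorname{int}\Lambda\}$. There is a function $\Phi(x,y)$, holomorphic in $x\in\cT$ and linear in $y\in\bbV$, such that $|\Phi(x,y)|\le2R\|y\|/\phi$. For real $x\in\cT$ we have $\Psi(x,y)=\im\Phi(x,y)$.
\end{itemize}
\end{lemma}

\begin{proof}
Consider
\[
g_{x,y}(\zeta)=\frac{\partial_yh(x-\zeta\se)}{h(x-\zeta\se)} .
\]
Let $x$ be real, $y\in\operatorname{int}\Lambda$ and $\im\zeta>0$. By \eqref{eq:tube} and conjugation, all roots $\xi_i$ of $\xi\mapsto h(x-\zeta\se+\xi y)$ lie in the open upper half-plane. Hence $g_{x,y}(\zeta)=\sum_i(-1/\xi_i)$ has positive imaginary part. A real rational function with this property that vanishes at infinity has the form
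\[
g_{x,y}(\zeta)=\int\frac{\mu_{x,y}(\de\lambda)}{\lambda-\zeta},
\]
where $\mu_{x,y}$ is a positive measure on its poles. These poles are eigenvalues of $x$.

By linearity, the representation holds for all $y\in\bbV$ with a signed measure $\mu_{x,y}$ that is linear in $y$. By continuity, $\mu_{x,y}$ is nonnegative for $y\in\Lambda$. Direct differentiation gives $\mu_{x,\se}=\sum_i\delta_{\lambda_i(x)}$. Euler's identity gives $g_{x,x}=R+\zeta g_{x,\se}$, so $\mu_{x,x}=\sum_i\lambda_i(x)\delta_{\lambda_i(x)}$.

Define
\[
f(\zeta)=\frac1{1+\exp\big((\zeta+\eta_*)/(4\varrho)\big)},\qquad
\Psi(x,y)=\int f\,\de\mu_{x,y}.
\]
Property $(a)$ follows from $0\le f\le1$ on $\reals$ and $-\|y\|\se\preceq y\preceq\|y\|\se$. For $(b)$, note that $\Psi(x,x)=\sum_i\lambda_if(\lambda_i)$. Every term is at most $4\varrho e^{-\eta_*/(4\varrho)}$, and a term with $\lambda_i\le-\eta_*$ is at most $-\eta_*/2$.

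For $(c)$, let $\zeta_0=-3\varrho/\sin\phi$ and let $\Gamma$ be the ray $\{\zeta_0+\xi e^{-\ii\phi}:\xi\ge0\}$, oriented outwards. Consider the closed wedge between $\Gamma$ and its conjugate that contains the positive axis. In the part with $\re\zeta\le0$ we have $|\im\zeta|\le4\varrho$. There the exponential in $f$ has positive real part, so $|f|\le1$. In the part with $\re\zeta\ge0$, the assumption $\eta_*\ge4\varrho$ gives $|f(\zeta)|\le2e^{-\re\zeta/(4\varrho)}$. Thus $f$ is holomorphic on the wedge, and
\[
\int_\Gamma|f|\,|\de\zeta|\le\frac{3\varrho}{\sin\phi\cos\phi}+\frac{8\varrho}{\cos\phi}\le\frac{4\varrho}{\phi}.
\]
If $x\in\cT$ and $\zeta\in\Gamma$, then $\im(e^{\ii\phi}(x-\zeta\se))-\varrho\se\in\operatorname{int}\Lambda$. By \eqref{eq:tube} and homogeneity, the polynomial $\xi\mapsto h(x-\zeta\se+\xi y)$ has no root with $|\xi|\,\|y\|\le\varrho$. Hence $|g_{x,y}(\zeta)|\le R\|y\|/\varrho$. The function
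\[
\Phi(x,y)=-\frac1\pi\int_\Gamma f(\zeta)\,g_{x,y}(\zeta)\,\de\zeta
\]
is therefore holomorphic on $\cT$ and obeys the stated bound. If $x\in\cT$ is real, its eigenvalues exceed $\zeta_0$. For real $\lambda>\zeta_0$, Cauchy's formula on the wedge reads $f(\lambda)=\pi^{-1}\im\int_\Gamma f(\zeta)(\zeta-\lambda)^{-1}\de\zeta$. Integrating against $\mu_{x,y}$ gives $\Psi=\im\Phi$.
\end{proof}

\subsection{An inequality on the polydisc}

Let $F$ be a function on $\bbD^{K\times\Theta}$ and let $a\in\bbD\setminus\{0\}$. For $q\in[\Theta]^K$ and $I\subseteq[K]$, let $z^{q,I}$ be the point whose coordinates $(i,q_i)$, $i\in I$, equal $a$, and whose other coordinates vanish. Put
\begin{align}
F_j(q)=\sum_{U\subseteq[K]:\,|U|=j}\ \sum_{I\subseteq U}(-1)^{|U\setminus I|}F(z^{q,I}).\label{eq:Fj}
\end{align}
By M\"obius inversion, $F(z^{q,[K]})=\sum_jF_j(q)$.

\begin{lemma}\label{lem:polydisc}
Let $J=|a|^2/(1-|a|^2)$, and suppose that $\vartheta=(\sqrt{\Theta/J}-1)/2$ is positive. Let $F$ be holomorphic, with values in a finite-dimensional Hilbert space, and assume $|F|\le M$. Then, for $q$ uniform in $[\Theta]^K$ and every $j$,
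\[
\E_q|F_j(q)|^2\le M^2\vartheta^{-2j}.
\]
\end{lemma}

\begin{proof}
We work in the Hardy space $H^2(\bbD^\Theta)$, whose squared norm is the sum of the squared moduli of the Taylor coefficients. Let $a_u\in\bbD^\Theta$ have coordinate $u$ equal to $a$ and all other coordinates zero. Applying Cauchy--Schwarz to the coefficients of the pure powers of each $z_u$ gives
\begin{align}
\|g\|_{H^2}^2\ge|g(0)|^2+\frac1J\sum_{u=1}^\Theta|g(a_u)-g(0)|^2.\label{eq:bessel}
\end{align}
Take a complex number $\xi$ with $|\xi|^2=J/\Theta<1$, and define
\[
\psi(z)=\frac1{\sqrt2}\Big(1+\frac\xi J\sum_{u=1}^\Theta\frac{\bar az_u}{1-\bar az_u}\Big).
\]
Then $\|\psi\|_{H^2}=1$, $\psi(0)=1/\sqrt2$ and $\psi(a_u)=(1+\xi)/\sqrt2\neq0$.

For $g\in H^2$, write $g(0)=\psi(0)g_0$ and $g(a_u)=\psi(a_u)(g_0+d_u)$. Let $\E_u$ be the uniform average over $u$. By \eqref{eq:bessel} and convexity,
\[
\|g\|_{H^2}^2\ge\frac12|g_0|^2+\frac12\E_u\Big|g_0+\frac{1+\xi}{\xi}d_u\Big|^2\ge\E_u|g_0+\theta d_u|^2,
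\qquad\theta=\frac12+\frac1{2\xi}.
\]
So the linear map $g\mapsto(g_0+\theta d_u)_u$ is a contraction from $H^2(\bbD^\Theta)$ to $L^2([\Theta])$. Its $K$-th tensor power is also a contraction, and remains one on Hilbert-valued functions.

Apply this tensor power to $F(z)\prod_{i=1}^K\psi(z_{i,\cdot})$, whose $H^2$ norm is at most $M$. The image is the function $q\mapsto\sum_j\theta^jF_j(q)$. Hence
\begin{align}
\E_q\Big|\sum_j\theta^jF_j(q)\Big|^2\le M^2 .\label{eq:circle}
\end{align}
As the argument of $\xi$ varies, $\theta$ runs over the circle with center $1/2$ and radius $\vartheta+1/2$. The left side of \eqref{eq:circle} is subharmonic in $\theta$, so the bound also holds on the circle $|\theta|=\vartheta$. Averaging over that circle gives $\sum_j\vartheta^{2j}\E_q|F_j(q)|^2\le M^2$.
\end{proof}

\subsection{Interpolating between unplanted and planted vertices}\label{sec:interp}

\begin{lemma}\label{lem:interp}
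Fix $s\ge2$ and let $\phi=n^{-2\delta}$. For large $n$, there are a holomorphic function $\omega$ on $\bbD$ and a point $a\in\bbD$ with
\[
\omega(0)=0,\qquad\omega(a)=1,\qquad(1-|a|)^{-1}\le n^{10\delta+o(1)},
\]
such that all $\xi,\xi'\in\omega(\bbD)$ satisfy
\[
|\xi\xi'|\le5,\qquad-\phi\le s^2\log(1/\gamma)\,\im(\xi\xi')\le1 .
\]
\end{lemma}

\begin{proof}
Let $\alpha=1/(4s^2\log(1/\gamma))\le1$ and $\beta=\phi\alpha$. Let $\cD$ be the rectangle $-\beta<\re\xi<2$, $-\beta<\im\xi<\alpha$. For $\xi,\xi'\in\cD$ we have $|\xi\xi'|\le5$ and $-4\beta\le\im(\xi\xi')\le4\alpha$, as required. Take a conformal map $\omega:\bbD\to\cD$ with $\omega(0)=0$, and put $a=\omega^{-1}(1)$.

The hyperbolic distance in $\cD$ from $0$ to $1$ equals $\log\frac{1+|a|}{1-|a|}$. By the Schwarz lemma, it is at most the integral of $2/\operatorname{dist}(\xi,\partial\cD)$ along any path joining these points. Use the polygonal path through $0$, $(1+\ii)\alpha/4$, $1+\ii\alpha/4$ and $1$. On its first and last segments the distance to the boundary is $\im\xi+\beta$. On the middle segment it is at least $\alpha/4$. The integral is therefore at most
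\[
(2\sqrt2+2)\log\Big(1+\frac1{4\phi}\Big)+\frac8\alpha\le5\log(1/\phi)+32s^2\log(1/\gamma).
\]
Hence $(1-|a|)^{-1}\le\phi^{-5}\gamma^{-32s^2}=n^{10\delta+o(1)}$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:main}}\label{sec:induction}

Lemma \ref{lem:lowdeg} with $j=0$ gives $\|x_b^D\|\le\eta_0m^{-r}=\eta_r\bm^{-r}$ w.o.p. This proves the proposition whenever $r\ge t$, and in particular for $t=0$. Assume that it holds for $t$, for all fixed $r$ and all fixed $D\ge2t$. We prove it for $t+1$, and may suppose that $r\le t$.

Let $S\subseteq[k]$ index the blocks met by $\sigma$, and put
\[
\eta=\eta_t\bm^{-r},\qquad\eta_*=\tfrac12\eta\,n^{-\delta}=\tfrac12\eta_{t+1}\bm^{-r}.
\]
Note that $\eta_*\ge\frac12n^{-2t}$. We will show that for every fixed $N$ there is a fixed $D\ge2t+2$ such that
\begin{align}
\prob\big\{\nu(x_b^D)\ge\eta_*\big\}=O(n^{-N}/\eta_*).\label{eq:goal}
\end{align}
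This suffices. Indeed, if $D,D'\ge2t+2$, then every $H$ occurring in $\ell_D-\ell_{D'}$ has $|V(H)\setminus S|\ge t+2$. Lemma \ref{lem:lowdeg} then gives $\|x_b^D-x_b^{D'}\|\le\eta_*$ w.o.p. Since $N$ is arbitrary, $\nu(x_b^{D'})\le2\eta_*$ w.o.p.\ for each fixed $D'\ge2t+2$.

Given $N$, we choose integers $d$, $D\ge d+2t+2$ and $s$, in this order. Each is large in terms of $N,t,C,\delta$ and the preceding ones. Set
\[
\Theta=\lceil n^{13\delta}\rceil,\qquad\phi=n^{-2\delta},\qquad B=\gamma^{-6s^2}=n^{o(1)},\qquad\varrho=6B\phi\eta .
\]
For large $n$ we have $k\Theta/\bm\le\phi$, $\varrho\ge n^{-2t-1}$ and $\eta_*/\varrho=n^{\delta-o(1)}$. Let $\Psi,\Phi,\cT$ be given by Lemma \ref{lem:test}, and abbreviate $x=x_b^D$.

\paragraph{Step 1: Decoys.}
Independently of $G$, choose $\Theta$ distinct uniformly random vertices in each block outside $S$. Let $W$ consist of these \emph{decoys} together with $\sigma$. Call a cross pair \emph{inner} if it is contained in $W$. Let $\cF$ be the sigma-field generated by $W$ and by the status in $G$ of all pairs that are not inner.

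Below, $\tau$ ranges over the partial transversals with $\sigma\subseteq\tau\subseteq W$ and $|\tau|\le s$. Define
\[
b_\tau(v)=b(v)\,\ind(v\cap W=\tau),\qquad y_\tau=\E\big[x^D_{b_\tau}\,\big|\,\cF\big].
\]
Given $W$, the induction hypothesis applies to $b_\tau$, with $\tau$ in place of $\sigma$. It gives $\nu(x^D_{b_\tau})\le\eta\,\bm^{-|\tau\setminus\sigma|}$ w.o.p. Since $\nu$ is convex and $\nu(x^D_{b_\tau})\le n^D$ always,
\[
\nu(y_\tau)\le\eta\,\bm^{-|\tau\setminus\sigma|}+n^D\,\prob\big\{\nu(x^D_{b_\tau})>\eta\,\bm^{-|\tau\setminus\sigma|}\,\big|\,\cF\big\}.
\]
By Markov's inequality and a union bound, the event
\[
\cE=\big\{\nu(y_\tau)\le2\eta\,\bm^{-|\tau\setminus\sigma|}\text{ for all }\tau\big\}\in\cF
\]
holds w.o.p.

Call complex numbers $(w_\tau)$ \emph{admissible} if $0<|w_\tau|\le B$, $\arg w_\tau\in[-\phi,1]$, and $w_\sigma$ is real. Then $0\le\im(e^{\ii\phi}w_\tau)\le B$ for all $\tau$, and $\im(e^{\ii\phi}w_\sigma)\le B\phi$. At most $(k\Theta)^j$ of the sets $\tau$ have $|\tau\setminus\sigma|=j$. Hence, on $\cE$, all admissible weights satisfy
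\begin{align}
\im\Big(e^{\ii\phi}\sum_\tau w_\tau y_\tau\Big)\succeq-2B\eta\Big(\phi+\sum_{j\ge1}(k\Theta/\bm)^j\Big)\se\succeq-\varrho\,\se .\label{eq:admissible}
\end{align}

\paragraph{Step 2: Isolating the inner pairs.}
Define
\[
\tx(G)=\sum_\tau\Big(\prod_{uu'\subseteq\tau}L_{uu'}\Big)y_\tau .
\]
We claim that, if $D$ and $s$ are large enough, then w.o.p.
\begin{align}
\|x-\tx(G)\|\le n^{-N'},\qquad N'=N+d+C+2t+3 .\label{eq:close}
\end{align}
The conditional expectation defining $y_\tau$ deletes from $\ell_D(v)$ the terms that use a pair inside $\tau$. Expanding the product $\prod_{uu'\subseteq\tau}(1+(L_{uu'}-1))$, we find
\[
\tx(G)=\E_v\Big[b(v)\,\ind(|v\cap W|\le s)\sum_{H\in\mathcal H(v)}\chi_H(v)\Big].
\]
Here $\mathcal H(v)$ consists of those $H$ that have at most $D$ endpoints after the edges mapped by $v$ to inner pairs are removed. When $|v\cap W|\le s$, this family contains every $H$ with $|V(H)|\le D$, and only $H$ with $|V(H)|\le D+s$.

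The difference $x-\tx(G)$ thus has two parts. The first comes from the graphs with $D<|V(H)|\le D+s$. By Lemma \ref{lem:lowdeg}, applied given $W$, its seminorm is at most $\sqrt R\,n^{\delta-10\delta(D-r)}$ w.o.p. The second comes from the transversals $v\supseteq\sigma$ with $|v\cap W|>s$. Its seminorm is at most $n^D(k\Theta/m)^{s-r}\le n^{D-2\delta(s-r)}$. Choosing first $D$ and then $s$ proves \eqref{eq:close}.

\paragraph{Step 3: Planting a transversal among the decoys.}
Mark each inner pair independently with probability $1-\gamma$. Let $L'_{uu'}$ be the weight \eqref{eq:L} in the graph obtained by adding the marked pairs to $G$ as edges. Then
\[
c_{uu'}:=\log(L'_{uu'}/L_{uu'})\in[0,2\log(1/\gamma)].
\]
Let $q$ be uniform among the transversals with $\sigma\subseteq q\subseteq W$. For $I\subseteq[k]\setminus S$, let $G^{q,I}$ be $G$ with the marked pairs inside $\{q_i:i\in S\cup I\}$ added as edges. This modification changes only inner pairs, so it affects neither $y_\tau$ nor $\cE$.

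Take $\omega$ and $a$ from Lemma \ref{lem:interp}. Give each decoy $u$ a variable $z_u\in\bbD$ and put $\xi_u=\omega(z_u)$. Put $\xi_u=1$ for $u\in\sigma$. Define
\[
w_\tau(z)=\prod_{uu'\subseteq\tau}L_{uu'}\exp(c_{uu'}\xi_u\xi_{u'}),\qquad x(z)=\sum_\tau w_\tau(z)\,y_\tau .
\]
We have $\sum_{uu'\subseteq\tau}c_{uu'}\le s^2\log(1/\gamma)$. By Lemma \ref{lem:interp}, the weights $w_\tau(z)$ are admissible for every $z$. Identify the decoys with $[K]\times[\Theta]$, where $K=k-r$. In the notation of \eqref{eq:Fj}, we then have $x(z^{q,I})=\tx(G^{q,I})$.

Fix $G$, $W$ and the marks, and assume $\cE$. By \eqref{eq:admissible}, $x(z)\in\cT$ for all $z$. Hence $F(z)=\Phi(x(z),\cdot\,)$ is holomorphic. It takes values in the complexified dual of the Euclidean space defined by $|\cdot|$, and has norm at most $3R/\phi$. In Lemma \ref{lem:polydisc} we have $J\le n^{10\delta+o(1)}$, so $\vartheta\ge n^\delta$ for large $n$.

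Lemma \ref{lem:test}$(a)$ and $(c)$ give, for every $q$,
\[
0\le\Psi\big(\tx(G^{q,[k]\setminus S}),b(q)\big)=\sum_{j\ge0}\im F_j(q)[b(q)].
\]
Since $|b(q)|\le\sqrt R$, Lemma \ref{lem:polydisc} bounds the average over $q$ of the terms with $j>d$, in absolute value, by $3R^{3/2}\phi^{-1}\sum_{j>d}n^{-\delta j}$. We choose $d$ so that this is at most $n^{-N}$. Then, on $\cE$,
\begin{align}
\E_q\sum_{\substack{U\subseteq[k]\setminus S\\|U|\le d}}\ \sum_{I\subseteq U}(-1)^{|U\setminus I|}\,\Psi\big(\tx(G^{q,I}),b(q)\big)\ge-n^{-N}.\label{eq:truncated}
\end{align}

\paragraph{Step 4: Change of measure.}
Given $\cF$ and $q$, the law of $G^{q,I}$ has density $\prod_{\{i,j\}\subseteq S\cup I}L_{q_iq_j}$ with respect to the law of $G$. By inclusion--exclusion,
\[
\sum_{\substack{U\subseteq[k]\setminus S\\|U|\le d}}\ \sum_{I\subseteq U}(-1)^{|U\setminus I|}\prod_{\{i,j\}\subseteq S\cup I}L_{q_iq_j}
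=\sum_{H:\,|V(H)\setminus S|\le d}\chi_H(q)=:\ell'(q).
\]
Multiplying \eqref{eq:truncated} by $\ind(\cE)$ and taking expectations, we get
\begin{align}
\E\big[\ind(\cE)\,\Psi(\tx(G),b(q))\,\ell'(q)\big]\ge-n^{-N}.\label{eq:null}
\end{align}

We now replace $\tx=\tx(G)$ by $x$. The weights defining $\tx$ are admissible. So on $\cE$, by \eqref{eq:admissible}, the point $\tx+\zeta(x-\tx)$ lies in $\cT$ for all complex $\zeta$ with $|\zeta|\,\|x-\tx\|<\varrho$. If \eqref{eq:close} also holds, the Schwarz lemma and Lemma \ref{lem:test}$(c)$ give
\[
\big|\Psi(x,b(q))-\Psi(\tx,b(q))\big|\le\frac{4R}{\phi\varrho}\,n^{-N'}\le n^{-N-d}.
\]
Both events hold w.o.p., and we always have $|\ell'(q)|\le n^d$ and $|\Psi(\cdot\,,b(q))|\le R$. Therefore \eqref{eq:null} implies
\begin{align}
\E\big[\Psi(x,b(q))\,\ell'(q)\big]\ge-3n^{-N}.\label{eq:pairing}
\end{align}

\paragraph{Step 5: Conclusion.}
The decoys no longer appear in \eqref{eq:pairing}. The transversal $q$ is independent of $G$, and is uniform among the transversals containing $\sigma$. The function $b$ vanishes on all other transversals. By linearity, the left side of \eqref{eq:pairing} equals $m^r\,\E\Psi(x,x')$, where $x'=\E_v[\ell'(v)b(v)]$.

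Since $D\ge d+r$, the difference $\ell_D-\ell'$ consists of the terms with $|V(H)|\le D$ and $|V(H)\setminus S|>d$. Lemma \ref{lem:lowdeg} gives $\|x-x'\|\le\sqrt R\,n^{\delta-10\delta d}$ w.o.p., and $\|x-x'\|\le n^D$ always. If $d$ was chosen large enough in terms of $N$, $C$ and $\delta$, then Lemma \ref{lem:test}$(a)$ yields
\[
\E\Psi(x,x)\ge-4n^{-N}.
\]
Combining this with Lemma \ref{lem:test}$(b)$, we obtain
\[
\tfrac12\eta_*\,\prob\{\nu(x)\ge\eta_*\}\le4n^{-N}+4R\varrho\exp\big(-n^{\delta-o(1)}\big).
\]
This is \eqref{eq:goal}, and the induction is complete.\qed

\begin{thebibliography}{99}
\small

\bibitem{AKS98} N.~Alon, M.~Krivelevich and B.~Sudakov, \emph{Finding a large hidden clique in a random graph}, Random Structures \& Algorithms 13 (1998).

\bibitem{ADO19} A.~Atserias, A.~Dawar and J.~Ochremiak, \emph{On the power of symmetric linear programs}, arXiv:1901.07825.

\bibitem{BHK19} B.~Barak, S.~B.~Hopkins, J.~Kelner, P.~K.~Kothari, A.~Moitra and A.~Potechin, \emph{A nearly tight sum-of-squares lower bound for the planted clique problem}, SIAM J. Comput. 48 (2019).

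\bibitem{Bar16} A.~Barvinok, \emph{Combinatorics and Complexity of Partition Functions}, Springer, 2016.

\bibitem{BR13} Q.~Berthet and P.~Rigollet, \emph{Complexity theoretic lower bounds for sparse principal component detection}, COLT 2013.

\bibitem{BFP13} G.~Braun, S.~Fiorini and S.~Pokutta, \emph{Average case polyhedral complexity of the maximum stable set problem}, arXiv:1311.4001.

\bibitem{BFPS15} G.~Braun, S.~Fiorini, S.~Pokutta and D.~Steurer, \emph{Approximation limits of linear programs (beyond hierarchies)}, Math. Oper. Res. 40 (2015).

\bibitem{BBH18} M.~Brennan, G.~Bresler and W.~Huleihel, \emph{Reducibility and computational lower bounds for problems with planted sparse structure}, COLT 2018.

\bibitem{BDP15} J.~Bri\"et, D.~Dadush and S.~Pokutta, \emph{On the existence of 0/1 polytopes with high semidefinite extension complexity}, Math. Program. 153 (2015).

\bibitem{BCR19} J.~Brown-Cohen and P.~Raghavendra, \emph{Extended formulation lower bounds for refuting random CSPs}, arXiv:1911.02911.

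\bibitem{DM15} Y.~Deshpande and A.~Montanari, \emph{Improved sum-of-squares lower bounds for hidden clique and hidden submatrix problems}, COLT 2015, arXiv:1502.06590.

\bibitem{FK03} U.~Feige and R.~Krauthgamer, \emph{The probable value of the Lov\'asz--Schrijver relaxations for maximum independent set}, SIAM J. Comput. 32 (2003).

\bibitem{Gar59} L.~G{\aa}rding, \emph{An inequality for hyperbolic polynomials}, J. Math. Mech. 8 (1959).

\bibitem{Gul97} O.~G\"uler, \emph{Hyperbolic polynomials and interior point methods for convex programming}, Math. Oper. Res. 22 (1997).

\bibitem{HKP17} S.~B.~Hopkins, P.~K.~Kothari, A.~Potechin, P.~Raghavendra, T.~Schramm and D.~Steurer, \emph{The power of sum-of-squares for detecting hidden structures}, FOCS 2017.

\bibitem{Jer92} M.~Jerrum, \emph{Large cliques elude the Metropolis process}, Random Structures \& Algorithms 3 (1992).

\bibitem{KL26} P.~K.~Kothari and A.~D.~Lin, \emph{Exponential lower bounds on semidefinite programming relaxations for CSPs}, arXiv:2612.02300.

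\bibitem{LRS15} J.~R.~Lee, P.~Raghavendra and D.~Steurer, \emph{Lower bounds on the size of semidefinite programming relaxations}, STOC 2015.

\bibitem{MW15} Z.~Ma and Y.~Wu, \emph{Computational barriers in minimax submatrix detection}, Ann. Statist. 43 (2015).

\bibitem{MPW15} R.~Meka, A.~Potechin and A.~Wigderson, \emph{Sum-of-squares lower bounds for planted clique}, STOC 2015.

\bibitem{OD14} R.~O'Donnell, \emph{Analysis of Boolean Functions}, Cambridge University Press, 2014.

\bibitem{Ope26} OpenAI, \emph{Hyperbolicity cones without semidefinite lifts}, preprint, github.com/openai/math, October 2026.

\bibitem{PR20} A.~Potechin and G.~Rajendran, \emph{Machinery for proving sum-of-squares lower bounds on certification problems}, arXiv:2011.04253.

\bibitem{RRSW19} P.~Raghavendra, N.~Ryder, N.~Srivastava and B.~Weitz, \emph{Exponential lower bounds on spectrahedral representations of hyperbolicity cones}, SODA 2019.

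\bibitem{Ren06} J.~Renegar, \emph{Hyperbolic programs, and their derivative relaxations}, Found. Comput. Math. 6 (2006).

\bibitem{Sau20} J.~Saunderson, \emph{Limitations on the expressive power of convex cones without long chains of faces}, arXiv:1902.06401.

\bibitem{XFQT26} H.~Xu, S.~Fu, Y.~Qiao and D.~Tao, \emph{Sharp norms from finite structure: graph matrices and structured chaoses}, arXiv:2609.14266.

\end{thebibliography}

\end{document}
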